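\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}
\usepackage[nameinlink]{cleveref}

\newcommand{\Rbb}{\mathbb{R}}
\newcommand{\Tbb}{\mathbb{T}}
\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\Ebb}{\mathbb{E}}
\newcommand{\Palm}{\mathbf{P}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\av}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\In}{In}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
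\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title{On Fourier's Law for the Hard-Sphere Gas at Low Density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a gas of hard spheres of diameter $\eps$ in a slab of width $L$, in Boltzmann--Grad scaling, exchanging particles with two reservoirs. The motion inside the slab is Newtonian. We prove that the linear response of the outgoing flux, averaged over a time $S$, converges to the prediction of the stationary linearized Boltzmann equation as $\eps\to0$ and $S\to\infty$. No relation between $\eps$ and $S$ is imposed, so the infinite-time limit may be taken first, and the Knudsen number is arbitrary. For the Green--Kubo heat conductance $G_{\eps,S}(L)$ this gives Fourier's law,
\[
\limsup_{\eps\to0}\ \limsup_{S\to\infty}\ \Bigl|G_{\eps,S}(L)-\frac{\kappa}{L}\Bigr|\le\frac{C}{L^2},
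\]
where $\kappa$ is the Chapman--Enskog conductivity. No ergodicity or mixing hypothesis is used. Instead, we show that a typical particle can be knocked out of the slab by one additional reservoir particle without disturbing the rest of the gas. Integration by parts in the incoming Poisson process turns this fact into an estimate that is uniform in time.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

We consider heat conduction through hard spheres of diameter $\eps$ in the slab $\Omega=[0,L]\times\Tbb^2$. Each wall opens onto an ideal reservoir. At equilibrium the reservoirs have density $N=\eps^{-2}$ and velocity law $\mu(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$. The mean free path is then of order one, and $L$ plays the role of the inverse Knudsen number.

If one reservoir is slightly warmer than the other, kinetic theory predicts a steady current. It is computed from the stationary linearized Boltzmann equation
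\[
v_1\partial_{x_1}f=\Lcal f,\qquad 0<x_1<L,
\]
and for large $L$ it is proportional to the temperature difference divided by $L$. This computation takes the low-density limit first. The steady current of an actual gas is defined in the other order.

\emph{Does the Boltzmann equation give the correct heat current when the observation time tends to infinity before the diameter tends to zero?}

This is a low-density form of the problem of deriving Fourier's law from mechanics; see the surveys \cite{BLR,BGS19}.

The known derivations of the Boltzmann equation in a finite volume restrict the time in terms of $\eps$. Lanford \cite{Lanford} reaches a fraction of the mean free time. Deng, Hani, and Ma \cite{DHM24,DHM25} cover the lifespan of a regular solution, for times up to order $(\log|\log\eps|)^{1/2}$. At equilibrium, van Beijeren, Lanford, Lebowitz, and Spohn \cite{BLLS} derived the linear equation for a tagged particle and, for short times, the linearized equation. Bodineau, Gallagher, Saint-Raymond, and Simonella \cite{BGSS} extended the latter to all fixed kinetic times; see also \cite{LeBihan}. The time-dependent Stokes--Fourier system was obtained in two dimensions, on a slowly diverging time scale, in \cite{BGS17}. Infinite times are accessible once the limit has been taken: Miller \cite{Miller} proves exponential relaxation for correlated solutions of the Boltzmann hierarchy near equilibrium, and Esposito, Guo, Kim, and Marra \cite{EGKM} construct heat-conducting steady solutions of the Boltzmann equation.

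Results that take the infinite-time limit first concern problems that reduce to the motion of a single particle. Lebowitz and Spohn treated the Lorentz gas \cite{LS78} and the steady self-diffusion of colored hard spheres \cite{LS82}. Basile, Nota, Pezzotti, and Pulvirenti \cite{BNPP} derived Fick's law for the Lorentz gas between two particle reservoirs. Heat in an interacting gas is different, because it passes from particle to particle and its history does not end when any one of them leaves. Convergence on bounded time intervals does not decide the question. A nearly conserved quantity with a small weight and a long lifetime would be invisible on such intervals and could still change the steady current.

\subsection{Main results}
Start the gas at equilibrium and raise the temperature of the left reservoir to $1+\theta$ at constant pressure. Let $\mathcal Q_S$ be the heat delivered to the right reservoir during $[0,S]$, and define the conductance
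\[
G_{\eps,S}(L):=\frac1{NS}\,\frac{d}{d\theta}\Ebb_\theta\,\mathcal Q_S\Big|_{\theta=0}.
\]
\Cref{thm:fourier} states that, for every $L>0$, the joint limit exists and satisfies
\[
G(L):=\lim_{(\eps,S)\to(0,\infty)}G_{\eps,S}(L),\qquad
\frac\kappa L-\frac{2b}{L^2}\le G(L)\le\frac\kappa L .
\]
Here $\kappa$ is the Chapman--Enskog conductivity and $b$ is an explicit constant. The same limit is obtained from the equilibrium variance of $\mathcal Q_S$, which is the Green--Kubo formula. Both statements follow from \Cref{thm:response}, which identifies the stationary response of the whole outgoing velocity distribution to any perturbation of the incoming one.

These are results on linear response: the derivative in $\theta$ is taken before $S\to\infty$. We make no claim about steady states at a fixed nonzero temperature difference, or about $L\to\infty$ at fixed $\eps$.

The proof studies the change $X$ in the total future outflow caused by adding one particle. The dynamics is chaotic, so we seek no pathwise bound on $X$. Two exact identities replace such a bound. First, along the trajectory of the added particle, $X$ changes only at collisions, and each jump is a difference of two quantities of the same kind. Averaging this identity produces the linearized Boltzmann operator, together with errors of the form $\psi X$, where the weight $\psi$ is small. Second, a reservoir particle can strike the added particle so that both leave without touching anything else. Up to bounded terms, $X$ is then a derivative with respect to the incoming Poisson process, and we can integrate by parts. The cost is controlled by the variance of the outflow, which is exactly proportional to $S$.

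Compensating a perturbation by a variation of the driving noise, at the price of a Skorokhod integral, is a known idea in the ergodic theory of stochastic equations \cite{HM}. Our finite-time estimates use the domination by the invariant measure that underlies \cite{BLLS,LS82}, and the usual geometric exclusion of recollisions \cite{Lanford}. They are proved here in the form we need.

\Cref{sec:setup,sec:results} give the model and the theorems. \Cref{sec:added} estimates the effect of finitely many added particles. \Cref{sec:proof} proves the time-uniform inequality and \Cref{thm:response}. Fourier's law is deduced in \Cref{sec:fourier}, and \Cref{sec:appendix} solves the kinetic boundary problem.

\section{The open gas and its kinetic limit}\label{sec:setup}
Throughout, $\Tbb^2=\Rbb^2/\mathbb Z^2$, $N=\eps^{-2}$, $\ell=\log(1/\eps)$, and $\jap v=(1+|v|^2)^{1/2}$. A quantity is \emph{negligible} if it is $O(\eps^k)$ for every $k$. Constants may depend on $L$.

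\subsection{Dynamics and equilibrium}
We include the reservoirs in the state. A configuration $\eta$ is a set of points $z=(x,v)$ with $x\in\Rbb\times\Tbb^2$ and $v\in\Rbb^3$. It is \emph{admissible} if no two centers lying in $\Omega$ are at distance less than $\eps$. Particles in $\Omega$ move freely and collide elastically. Particles outside $\Omega$ move freely and do not interact. A particle arriving at a wall enters the slab, unless it would overlap a particle in $\Omega$. In that case it is \emph{blocked} and reflected specularly. A \emph{contact} is a collision or a block. Two trajectories \emph{touch} if, at some time, both lie in $\Omega$ at distance at most $\eps$.

Let $\Pbb$ be the Poisson law of intensity $N\mu(v)\,dx\,dv$ conditioned on admissibility. The dynamics is a billiard flow in which finitely many particles reach $\Omega$ in bounded time. As for ordinary hard spheres \cite{Alexander}, it is defined almost surely, preserves $\Pbb$, and is reversed by $v\mapsto-v$.

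Let $\Gamma_-$ and $\Gamma_+$ be the incoming and outgoing parts of $\{0,L\}\times\Rbb^3$. We give them the measure $|v_1|\mu\,dv$ and write $\langle\cdot,\cdot\rangle_\pm$ for the inner products. Under $\Pbb$, the arrivals at the walls during $(0,S)$ form a Poisson process on $(0,S)\times\Tbb^2\times\Gamma_-$ of intensity
\[
\lambda(da)=N|v_1|\mu(v)\,dt\,dx\,dv,
\]
independent of the other initial particles. By time reversal, the departures also form a Poisson process, with the corresponding intensity on $\Gamma_+$. A blocked particle counts as an arrival and as a departure. We write $\In(h)$ for the sum of $h$ over the arrivals in $(0,S)$, and $\Out(g)$ for the sum of $g$ over the departures.

\subsection{Marked particles and Poisson identities}
On pairs consisting of a marked particle and its environment, define
\[
\Palm(dz,d\eta):=\one_{\{\eta+z\text{ admissible}\}}\,\mu(v)\,dz\,\Pbb(d\eta).
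\]
The definition of $\Pbb$ gives the insertion formula
\begin{equation}\label{eq:insertion}
\Ebb\sum_{z\in\eta}F(z,\eta-z)=N\int F\,d\Palm .
\end{equation}
In particular, the flow preserves $\Palm$. A ball at $(x,v)$ is hit by particles $(x-\eps n,w)$ with $n\in\mathbb S^2$ and $(w-v)\cdot n>0$. Since $N\eps^2=1$, the flux form of \cref{eq:insertion} gives such hits the measure
\begin{equation}\label{eq:flux}
dt\,\beta_v(dw,dn)\,\Pbb(d\eta),\qquad
\beta_v(dw,dn):=\bigl((w-v)\cdot n\bigr)_+\,\mu(w)\,dw\,dn,
\end{equation}
restricted by admissibility. Here $\eta$ consists of the remaining particles. The total mass of $\beta_v$ is $\nu(v)\asymp\jap v$. Given $w$, the outgoing velocities $v',w'$ are antipodal and uniformly distributed on the sphere with diameter $[v,w]$. Writing $v'=v+\rho n$ shows that each has density at most $C/|\cdot-v|$ under $\beta_v$.

We use two standard tools. Let $\omega$ denote the whole trajectory, let $\omega+a$ be the trajectory with one extra arrival $a$, and put $D_aF=F(\omega+a)-F(\omega)$. For bounded $\Psi$, the Skorokhod integral is
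\[
\delta\Psi:=\sum_{a\in\omega}\Psi(a,\omega-a)-\int\Psi(a,\omega)\,\lambda(da).
\]
It has mean zero, and the Mecke formula gives, for $F$ with finite moments \cite{Last},
\begin{align}
\Ebb\int\Psi(a)\,D_aF\,\lambda(da)&=\Ebb[F\,\delta\Psi],\label{eq:duality}\\
\Ebb(\delta\Psi)^2&=\Ebb\int\Psi^2\,d\lambda+\Ebb\iint D_{a'}\Psi(a)\,D_a\Psi(a')\,\lambda(da)\lambda(da').\label{eq:isometry}
\end{align}
Next, condition a Poisson process of finite intensity $\mathfrak m$ to contain no incompatible pair. Suppose that each point is incompatible with a set of $\mathfrak m$-measure at most $1/2$. Then, for bounded $F$,
\begin{equation}\label{eq:poincare}
\Var F\le2\,\Ebb\int_{\eta+y\text{ admissible}}|F(\eta+y)-F(\eta)|^2\,\mathfrak m(dy).
\end{equation}
This is due to Kondratiev and Lytvynov \cite{KL}; see \cite[Appendix B]{KVZ} for general state spaces. In our setting the excluded measure is $O(\eps)$.

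\subsection{The stationary linearized equation}
We split the linearized collision operator as $\Lcal=\Lcal_1+K$, where
\[
\Lcal_1f(v)=\int[f(v')-f(v)]\,d\beta_v,\qquad Kf(v)=\int[f(w')-f(w)]\,d\beta_v .
\]
The operator $\Lcal$ is symmetric and nonpositive in $L^2(\mu)$, and its kernel is spanned by $1,v,|v|^2$. A function is \emph{tempered} if it is $O(e^{\gamma|v|^2})$ for every $\gamma>0$. Such a function lies in $L^p(\mu)$ for all $p<\infty$. Put
\[
A(v):=\tfrac12(|v|^2-5).
\]
The following facts are classical; a short proof is in \Cref{sec:appendix}.

\begin{lemma}\label{lem:slab}
For tempered $h$ on $\Gamma_-$, the problem
\begin{equation}\label{eq:slab}
v_1\partial_{x_1}f=\Lcal f\quad\text{in }(0,L)\times\Rbb^3,\qquad f|_{\Gamma_-}=h,
\end{equation}
has a unique tempered solution. The map $\Scal h:=f|_{\Gamma_+}$ extends to a contraction from $L^2(\Gamma_-)$ to $L^2(\Gamma_+)$. Moreover, $\Lcal B=v_1A$ has a tempered solution $B$ that is odd in $v_1$.
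\end{lemma}

\section{Precise main results}\label{sec:results}
If the intensity of arrivals is multiplied by $1+\theta h+O(\theta^2)$, the derivative at $\theta=0$ of the mean of $\Out(g)$ is its equilibrium covariance with $\In(h)$. We therefore define
\[
\Rcal_{\eps,S}(h,g):=\frac1{NS}\Cov\bigl(\In(h),\Out(g)\bigr).
\]
Both point processes are Poisson, so for all $\eps$ and $S$,
\begin{equation}\label{eq:contraction}
\Var\Out(g)=NS\|g\|_+^2,\qquad |\Rcal_{\eps,S}(h,g)|\le\|h\|_-\|g\|_+ .
\end{equation}

\begin{theorem}\label{thm:response}
For every $L>0$, $h\in L^2(\Gamma_-)$, and $g\in L^2(\Gamma_+)$,
\[
\lim_{(\eps,S)\to(0,\infty)}\Rcal_{\eps,S}(h,g)=\langle\Scal h,g\rangle_+ .
\]
That is, the difference is smaller than any given positive number whenever $\eps\le\eps_0$ and $S\ge S_0$, for suitable $\eps_0>0$ and $S_0<\infty$.
\end{theorem}

The heat flux is the energy flux minus the convected enthalpy, which is $5/2$ per particle. It is therefore the flux of $A$. With $A_l$ and $A_r$ denoting $A$ restricted to the left and right walls, set
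\[
\mathcal Q_S:=\Out(A_r)-\In(A_r).
\]
In the definition of $G_{\eps,S}(L)$, the expectation $\Ebb_\theta$ refers to a left reservoir at temperature $1+\theta$ and density $N/(1+\theta)$. Finally, put
\[
\kappa:=-\int v_1AB\,\mu\,dv>0,\qquad b:=\int|v_1|B^2\mu\,dv .
\]

\begin{theorem}\label{thm:fourier}
For every $L>0$, the limits
\[
G(L)=\lim_{(\eps,S)\to(0,\infty)}G_{\eps,S}(L)=\lim_{(\eps,S)\to(0,\infty)}\frac{\Var\mathcal Q_S}{2NS}
\]
exist and agree, and $\kappa/L-2b/L^2\le G(L)\le\kappa/L$. In particular,
\[
\lim_{L\to\infty}\ \limsup_{\eps\to0}\ \limsup_{S\to\infty}\ \bigl|L\,G_{\eps,S}(L)-\kappa\bigr|=0 .
\]
\end{theorem}

\section{Estimates for finitely many added particles}\label{sec:added}
All statements in this section concern a bounded time interval $[0,T]$, on which the constants may depend. They hold in either direction of time. We begin with an elementary bound on the rays that can meet a given curve.

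\begin{lemma}\label{lem:shadow}
Let $U\ge1$, and let $y(s)$ be a $U$-Lipschitz curve in $\Rbb\times\Tbb^2$. The set of $|v|\le U$ such that $|x+sv-y(s)|\le3\eps$ for some $s\in[s_0,T]$ has volume at most $CU^3\eps^2/s_0^2$.
\end{lemma}
\begin{proof}
We may assume $s_0\ge\eps$. Take a grid of mesh $\eps/U$ in $[s_0,T]$. At a grid time $s$, the velocity must lie in one of at most $CU^2$ balls of radius $5\eps/s$, one for each periodic image. Sum their volumes.
\end{proof}

\subsection{Exploring a perturbation}
Take $\eta$ with law $\Pbb$ and run two copies of the gas from it. Insert a bounded number of \emph{seeds}, each at a prescribed time and phase point, in one or both copies. We discard the outcomes in which an insertion creates an overlap.

The seeds are \emph{explicit}. Any other particle becomes explicit, in both copies, when it has a contact with an explicit particle in either copy. The remaining particles form the \emph{background}, which is the same in the two copies. The \emph{history} lists the contacts with the background, and it determines the explicit trajectories.

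Let $\Ecal(t)$ be the sum of $\jap w^2$ over all seeds and all particles that are explicit at time $t$, where $w$ is the velocity a particle had when it became explicit. By conservation of energy, $\Ecal$ bounds both the number of explicit particles and the sum of their squared speeds in each copy.

Put $\alpha=\eps^{1/100}$. A family of space-time lines is \emph{spread} if every velocity satisfies $|v_1|\ge\alpha$ and the velocities of distinct lines differ by at least $\alpha$.

\begin{lemma}\label{lem:explore}
\begin{enumerate}
\item[(a)] For $m\ge1$, we have $\Pbb\bigl(\Ecal(T)>C(\Ecal(0)+m)\bigr)\le Ce^{-m}$.
\item[(b)] Let $\Tcal$ be a bounded number of straight segments with speeds at most $\ell$, which do not act on the gas. Suppose that $\Ecal(0)\le c\ell$ and that the lines of the seeds and of $\Tcal$ are spread. Suppose also that, after insertion, freely moving seeds would touch neither $\Tcal$ nor another seed of the same copy. Then, with probability $1-O(\eps^c)$, the insertions create no overlap, every contact of an explicit particle is a collision with a background particle, and no explicit particle touches $\Tcal$ after its insertion or first collision.
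\end{enumerate}
\end{lemma}
\begin{proof}
The joint law of the history and the current background is at most $\mathsf W\otimes\Pbb$, where $\mathsf W$ contains a factor $dt\,\beta_v(dw,dn)$ for each collision of an explicit particle of velocity $v$ with the background. Indeed, between contacts the background follows its own flow, which preserves $\Pbb$. At a contact, \cref{eq:flux} removes the partner and again leaves a law bounded by $\Pbb$.

Blocks contribute two further kinds of factors. Blocking a background arrival has weight at most $C|w|\mu(w)\,dw\,dt$, and occurs only while the explicit particle is within $\eps$ of a wall. An explicit particle arrives at a wall at most once in each copy, and each background particle that it then overlaps has weight at most $C\eps\mu(w)\,dw$. In the sums below, this second kind gives a factor $e^{C\eps}$ per explicit particle, which we absorb in the constants.

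(a) The weight for adding a particle of velocity $w$ is at most $C\Ecal\jap w\mu(w)\,dw\,dt$. Hence there is $C_1$ such that $\int e^{\vartheta(t)\Ecal(t)}d\mathsf W$ is nonincreasing whenever $\vartheta\le1/4$ and $\vartheta'=-C_1$. Starting from $\vartheta=0$, we see that
\begin{equation}\label{eq:weight}
\mathsf W\{\Ecal(t)\le m\}\le e^{Cm},\qquad t\le T.
\end{equation}
Starting from $\vartheta=1/4$, we see that the continuations of such a history over the time $\tau=1/(8C_1)$ that reach $\Ecal>m'$ have weight at most $e^{Cm-m'/8}$. Thus
\[
\Pbb\bigl(\Ecal(t)\le m,\ \Ecal(t+\tau)>C_2m\bigr)\le e^{-m}
\]
for $C_2$ large. Iterating $\lceil T/\tau\rceil$ times proves (a).

(b) By (a) we may restrict to $\Ecal(T)\le c'\ell$, where $c'$ is so small that the bound in \cref{eq:weight} is at most $\alpha^{-1/2}$. Suppose the lines created so far are spread, and consider the next contact with the background. Call its explicit line the parent. We discard the following parameters.
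\begin{itemize}
\item Blocks, collisions within $2\eps$ of a wall, and overlaps of a seed with the background. Their weight is at most $\ell^C\eps/\alpha$.
\item Times at which the parent is within $\alpha^2$ of another explicit line, seed line, or line of $\Tcal$. Their measure is at most $\ell^C\alpha$.
\item Velocities for which the enlarged family is not spread. By the density bounds following \cref{eq:flux}, their weight is at most $\ell^C\alpha$.
\item Velocities for which a new line later comes within $2\eps$ of one of those other lines. This takes a time at least $\alpha^2/(4\ell)$, so \Cref{lem:shadow} bounds the weight by $\ell^C\eps^2\alpha^{-5}$.
\item Velocities for which the two outgoing particles meet again around the torus. Their relative velocity has a uniform direction, so the weight is at most $\ell^C\eps^2$.
\end{itemize}
If nothing is ever discarded, the conclusion holds. Summing over the first discarded step bounds the probability of the contrary by $\ell^C\alpha^{1/2}$.
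\end{proof}

\subsection{Free segments and the tagged-particle limit}
We next identify the limit of the exploration. It suffices to compute the probability that the gas avoids a given family of segments.

\begin{lemma}\label{lem:limit}
\begin{enumerate}
\item[(a)] Let $\Tcal$ be a spread family of boundedly many segments in $\Omega$, with velocities $|u_i|\le\ell$ and durations $t_i$. The probability that no particle touches $\Tcal$ is $\exp\bigl(-\sum_i\nu(u_i)t_i\bigr)+O(\eps^c)$.
\item[(b)] Place seeds within distance $\eps$ of a fixed point, so that seeds of the same copy do not overlap and are moving apart. For almost every choice of their velocities, each seed converges in law, until it leaves $\Omega$, to the jump process with generator $v\cdot\nabla_x+\Lcal_1$. A seed present only in the first copy and a seed present only in the second become independent.
\end{enumerate}
\end{lemma}
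\begin{proof}
(a) Let $P(t)$ be the probability of no touch before time $t$. Touches at the start of a segment or within $2\eps$ of a wall have probability $O(\eps^c)$. By \cref{eq:flux}, the other first touches occur at rate
\[
\sum_i\int\Pbb\bigl(\text{the past of }\eta+y\text{ has not touched }\Tcal\bigr)\,d\beta_{u_i},
\]
where the sum is over the segments present at time $t$ and $y$ is the particle in contact. Apply \Cref{lem:explore}(b) backward in time to the copies $\eta$ and $\eta+y$. The exclusions in its proof show that its hypotheses hold outside a set of $(t,w,n)$ of weight $O(\eps^c)$. The integrand is then $P(t)+O(\eps^c)$. Thus $P'=-\sum_i\nu(u_i)P$, up to an error of total mass $O(\eps^c)$.

(b) By \Cref{lem:explore} we may restrict to histories with bounded $\Ecal$ in which all contacts are collisions with the background. The density of such a history relative to $\mathsf W$ is the $\Pbb$-probability of the following event: when the final background is run backward, with each partner reinserted at its collision time, it does not touch the explicit segments.

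For almost every history, \Cref{lem:explore}(b) applies with these partners as seeds and these segments as $\Tcal$. The reinsertions therefore change the probability by $o(1)$. By (a), the density tends to $\exp(-\sum\nu(u_i)t_i)$, the sum running over the distinct explicit segments in $\Omega$. This is the density of the process in which distinct explicit lines suffer collisions independently at rates $\beta_{u_i}$. Dominated convergence proves both assertions.
\end{proof}

\subsection{Erasing a particle}
We now describe the collisions that remove a particle without affecting the others. Fix $V\ge V_0:=300L+10$. Let $H_V$ be the union of the two unit balls centered at $\pm Ve_1$, and put $s_V=\int_{H_V}\mu$.

\begin{definition}\label{def:eraser}
For a pair $(z,\eta)$ with $x\in\Omega$, let $\Acal_V(z,\eta)$ be the set of $(w,n)$ with $w\in H_V$, $(w-v)\cdot n>0$, and $x-\eps n\in\Omega$ such that:
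\begin{enumerate}
\item[(i)] $|w-v|\ge(V+|v|)/3$, and $|v_1'|$, $|w_1'|$, $|v'-v|$, $|w'-v|$ are all at least $|w-v|/100$;
\item[(ii)] the backward ray from $(x-\eps n,w)$ does not touch the strict past of $\eta+z$;
\item[(iii)] after the collision, the two outgoing rays touch neither each other nor the future of $\eta$.
\end{enumerate}
Put $W_V(z,\eta):=\beta_v(\Acal_V(z,\eta))$.
\end{definition}

By (i), each of the three rays leaves the slab within unit time. Their velocities have densities at most $C_V\jap v$ under $\beta_v$. Moreover, $\sum\nu(u_i)t_i\le CL$ for these rays, uniformly in $V$ and $v$.

Adding a distant particle $y=(x_y,v_y)$ changes $\Acal_V$ very little. Explore the copies $\eta$ and $\eta+y$ forward, and the copies $\eta+z$ and $\eta+z+y$ backward, each for unit time. Let $\Ecal_y$ be the sum of the two final energies. Then
\begin{equation}\label{eq:change}
\beta_v\bigl(\Acal_V(z,\eta+y)\,\triangle\,\Acal_V(z,\eta)\bigr)\le C_V\bigl(\jap v\Ecal_y\bigr)^C\frac{\eps^2}{|x-x_y|^2}.
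\end{equation}
To see this, note that a difference between the copies spreads from $y$ along chains of explicit particles. After a time $s$ it is confined within distance $\Ecal_y(s+\eps)$ of $x_y$. A ray whose status changes must touch an explicit trajectory in that region, so $|x-x_y|\le C_V\jap v\Ecal_y(s+\eps)$ at the time of touching. Now apply \Cref{lem:shadow} to each explicit trajectory; the bound is trivial if this inequality allows $s\le\eps$. The left side of \cref{eq:change} vanishes unless $y$ meets $\Omega$ within unit time.

Put $r_0:=\eps e^{\sqrt\ell}$. We call $(z,\eta)$ \emph{isolated} if $x\in\Omega$, no particle of $\eta$ is within $r_0$ of $x$, and either $\operatorname{dist}(x,\partial\Omega)\ge2\eps$ or $|v_1|\le1$.

\begin{lemma}\label{lem:visible}
There is $c_0>0$, independent of $V$, such that the isolated pairs with $W_V<c_0s_V(V+|v|)$ have negligible $\Palm$-measure.
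\end{lemma}
\begin{proof}
We may fix $z$ with $|v|\le\ell/4$. Condition $\Pbb$ on the ball $B(x,r_0)$ being empty, which has probability $1-o(1)$. Put $\widehat W=W_V/(s_V(V+|v|))$, so that $\widehat W\le C$.

We first bound the mean from below. Away from the walls, take $w$ in the ball for which $w_1v_1\le0$. Within $2\eps$ of a wall, take $w$ coming from the opposite wall; then $x-\eps n\in\Omega$ for at least half of the flux. In both cases $|w-v|\ge(V+|v|)/3$, and the other conditions in (i) exclude less than $5\%$ of the flux. By \Cref{lem:limit}(a), the evolution of $\eta$ avoids the three rays with probability at least $e^{-CL}-o(1)$.

It remains to include $z$ in the past. Outside a negligible event, $z$ has no contact for a time $r_0/(3\ell)$, and its exploration has $\Ecal\le\ell^3$. By \Cref{lem:shadow}, including $z$ removes a weight at most $\ell^C(\eps/r_0)^2=o(1)$. Mutual touches of the outgoing rays also have weight $o(1)$. Hence $\Ebb\widehat W\ge4c_0$ with $c_0$ independent of $V$, and consequently $\Pbb(\widehat W\ge2c_0)\ge c$.

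We now prove concentration. Insertions with $|v_y|>\ell$ or $\Ecal_y>\ell^3$ make a negligible contribution. For the others, \cref{eq:change} and $|x-x_y|\ge r_0$ show that each increment of $\widehat W$ is $o(1)$. They also show that the squared increments have integral at most $\ell^C\eps^2/r_0\le\eps$ against $N\mu\,dy$.

Fix $k$, and set $a_j=c_0(1+j/k)$ and $P_j=\Pbb(\widehat W\le a_j)$. Apply \cref{eq:poincare} to a Lipschitz function of $\widehat W$ that equals $1$ below $a_j$ and $0$ above $a_{j+1}$. Its variance is at least $cP_j$, and its increments vanish unless $\widehat W\le a_{j+2}$. Thus $P_j\le\eps^{1/2}P_{j+2}$, up to a negligible error, for $j\le k-2$. Since $k$ is arbitrary, $P_0$ is negligible.
\end{proof}

\section{The erasure inequality and proof of the main theorem}\label{sec:proof}
By \cref{eq:contraction} and \Cref{lem:slab}, it suffices to prove \Cref{thm:response} for bounded $h$ and $g$. We fix them and allow constants to depend on them. Let $q=\Out(g)$. Let $q_t(\eta)$ be the sum of $g$ over the departures in $(t,S)$ when the state at time $t$ is $\eta$, and put
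\[
X(t,z,\eta):=q_t(\eta+z)-q_t(\eta).
\]
For a function $F(t,z,\eta)$, write
\[
\av F:=\frac1S\int_0^S\!\int_{x\in\Omega}F\,d\Palm\,dt,\qquad \|F\|_p:=\av{|F|^p}^{1/p}.
\]
The averages $\av F_\pm$ are defined in the same way with the flux measure on $\Tbb^2\times\Gamma_\pm$. By \cref{eq:duality},
\begin{equation}\label{eq:RX}
\Rcal_{\eps,S}(h,g)=\av{hX}_- .
\end{equation}

We use two speeds, $V_0$ and a larger $V_1$. A pair is \emph{good} if it is isolated and $W_V\ge c_0s_V(V+|v|)$ for both $V=V_0$ and $V=V_1$. By \Cref{lem:visible}, the pairs with $x\in\Omega$ that are not good have measure at most $\eps^{1-o(1)}$.

\subsection{The erasure inequality}
The next estimate bounds averages of $X$ uniformly in $S$. The weight may depend arbitrarily on the past. We need only control its dependence on reservoir particles that have not yet met anything.

Call $y$ \emph{fresh} for $(z,\eta)$ if $v_y\in H_V$, $y$ has not yet left the slab, and its backward ray does not touch the past of $\eta+z$. Define
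\[
|\psi|_V:=\sup\frac{|\psi|}{V+|v|},\qquad
I_V(\psi):=\frac1{s_V}\Bigl\langle\!\!\Bigl\langle\int_{y\text{ fresh}}|\psi(t,z,\eta+y)-\psi(t,z,\eta)|\,N\mu(v_y)\,dy\Bigr\rangle\!\!\Bigr\rangle .
\]

\begin{proposition}\label{prop:erasure}
Let $p=11/10$ and $V\in\{V_0,V_1\}$. If $\psi$ is supported on good pairs and on times in $[1,S-1]$, then
\[
|\av{\psi X}|\le C\|\psi\|_p+\Bigl(|\psi|_V\bigl(C_V\|\psi\|_p+C\,I_V(\psi)\bigr)\Bigr)^{1/2}.
\]
The constants are independent of $\eps$ and $S$, and $C$ is independent of $V$.
\end{proposition}
\begin{proof}
For an arrival $a$, let $t(a)$ be the first time its free line touches a particle of $\omega$, or its exit time if there is no touch. Suppose the touch is a collision at time $t$ with a particle $z$, with parameters $(w,n)$, and let $\eta$ be the rest of the configuration. We then set
\[
\Psi(a,\omega):=\psi(t,z,\eta)\,\frac{\one_{\Acal_V(z,\eta)}(w,n)}{W_V(z,\eta)} .
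\]
Otherwise we set $\Psi=0$. Thus $|\Psi|\le M:=|\psi|_V/(c_0s_V)$.

In the variables $(t,z,w,n)$, the measure $\lambda(da)$ becomes $dt\sum_z\beta_v(dw,dn)$, restricted by condition (ii). Hence \cref{eq:insertion} gives $\Ebb\int|\Psi|\,d\lambda=NS\|\psi\|_1$. If $\Psi(a,\omega)\ne0$, then in $\omega+a$ the two colliding particles leave before time $S$, and the others evolve as if $z$ had been deleted at time $t$. Therefore $|D_aq+X(t,z,\eta)|\le2\|g\|_\infty$. By \cref{eq:duality,eq:contraction},
\begin{equation}\label{eq:byparts}
|\av{\psi X}|\le C\|\psi\|_1+\|g\|_+\Bigl(\frac{\Ebb(\delta\Psi)^2}{NS}\Bigr)^{1/2}.
\end{equation}

The double integral in \cref{eq:isometry} is symmetric, and only arrivals with velocity in $H_V$ contribute to it. We order the two arrivals by $t(\cdot)$ and bound the effect of the earlier on the later by $2M$. This gives
\[
\Ebb(\delta\Psi)^2\le MNS\|\psi\|_1+4M\,\Ebb\iint_{t(a')\ge t(a)}|D_{a'}\Psi(a)|\,\lambda(da)\lambda(da').
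\]
In this integral, the state of $\omega+a'$ at time $t(a)$ is the state of $\omega$ together with one fresh particle $y$.

It may happen that $a$ hits $a'$ itself in $\omega+a'$. By the Mecke formula, the corresponding values of $|\Psi(a,\omega+a')|$ integrate to at most $\Ebb\int|\Psi|\,d\lambda$. In all remaining terms, $a$ is described by its parameters $(t,z,w,n)$ in $\omega$. Let a prime denote evaluation at $\eta+y$. Then
\[
\int\Bigl|\psi'\frac{\one_{\Acal_V'}}{W_V'}-\psi\frac{\one_{\Acal_V}}{W_V}\Bigr|\,d\beta_v
\le|\psi'-\psi|+\frac{2|\psi|}{W_V}\,\beta_v(\Acal_V'\triangle\Acal_V).
\]
The first term contributes at most $NS\,s_VI_V(\psi)$. By \cref{eq:change}, the integral of the second over fresh $y$ is at most
\[
C_V|\psi|\jap v^C\int_{|x_y-x|\le C_V,\ v_y\in H_V}\frac{\Ecal_y^C}{|x-x_y|^2}\,dy .
\]
The singularity is integrable. By Minkowski's inequality and \Cref{lem:explore}(a), the factor multiplying $|\psi|$ has bounded moments of all orders. H\"older's inequality bounds this contribution by $C_VNS\|\psi\|_p$. Substituting in \cref{eq:byparts} proves the claim.
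\end{proof}

\subsection{Regular windows}
\Cref{prop:erasure} says nothing about pairs that are not good. We must therefore stop following a marked particle shortly before it produces one. Put $r=\eps^{3/4}$ and $r_1=\ell^3r$, and divide time into \emph{windows} $[jr,(j+1)r]$.

When the marked particle collides, let $y$ and $y'$ be the states of its partner before and after the collision, and let $\hat\eta$ consist of all other particles. We call $(y,\hat\eta)$ and $(y',\hat\eta)$ the \emph{children} of the collision.

\begin{definition}\label{def:regular}
A window is \emph{regular} for a marked trajectory if, during that window:
\begin{enumerate}
\item[(R1)] the marked particle spends a time at most $r/4$ in $\Omega$ at pairs that are not isolated;
\item[(R2)] each of its contacts is a collision at distance at least $4\eps$ from the walls, with no third particle within $2r_0$;
\item[(R3)] it spends a time at most $r/4$ at isolated pairs that are not good, and all isolated children are good.
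\end{enumerate}
\end{definition}

In a regular window all children are good. By \Cref{lem:visible}, invariance, and \cref{eq:flux}, the failure of (R3) has negligible measure.

Conditions (R1) and (R2) are local. Outside a negligible event, all speeds near the slab stay below $\ell$ on a given bounded time interval. Since $Nr_1^3=\eps^{1/4}\ell^9$, we may also assume that no ball of radius $r_1$ near the slab holds more than $\ell$ particles at a given time or at the grid times of that interval. The ball of radius $r_1$ around the marked particle then contains an empty shell of width $r_1/(\ell+1)$. The particles inside this shell evolve on their own for a time $3r$, and no other particle comes within $2r_0$ of them.

\begin{lemma}\label{lem:regular}
The set of marked trajectories for which a given window is irregular has $\Palm$-measure at most $\eps^{7/4-o(1)}$.
\end{lemma}
\begin{proof}
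By the flux formula, (R2) fails on a set of measure at most $Cr(\eps+Nr_0^3)=\eps^{7/4-o(1)}$.

For (R1), we may assume that at most $20$ other particles lie within $r_1$, at a cost $O(\eps^4)$. Each of them arrives and departs at most once. Between these events, the particles inside the empty shell that lie in $\Omega$ form an isolated hard-sphere system in $\Rbb^3$. By the theorem of Burago, Ferleger, and Kononenko \cite{BFK}, the number of collisions in such a system is bounded in terms of the number of spheres. Hence the trajectories consist of boundedly many segments.

The time spent within $2\eps$ of a wall with $|v_1|>1$ is then $O(\eps)$. The time spent within $r_0$ of a particle with relative speed above $U=Cr_0/r$ is at most $r/16$, if $C$ is large. So the failure of (R1) requires a time $r/8$ within $r_0$ of a particle with relative speed at most $U$. By invariance and Markov's inequality, this has measure at most $CNr_0^3U^3=\eps^{7/4-o(1)}$.
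\end{proof}

\subsection{The transport identity}
Let $f$ solve \cref{eq:slab}, and put $\sigma=Kf$. Then $v_1\partial_{x_1}f=\Lcal_1f+\sigma$, so $f$ is the density of tagged particles emitted by the sources $h$ and $\sigma$. We first truncate these sources and then reproduce the construction in the gas.

Let $Z_s$ be the backward jump process, with generator $-v\cdot\nabla_x+\Lcal_1$, and let $\zeta$ be its exit time. From any state, with probability bounded below, it either exits within unit time or jumps to a velocity with $|v_1|\ge c\jap v$ and then exits with no further jump. Thus $\zeta$ has a uniform exponential tail, and so does the exit time of the forward process.

Fix a large $T$ and put $m=T^{1/10}$. Since $\sigma$ lies in every $L^p(\mu)$, we can choose continuous $\sigma_0$ and $h_0$, bounded by $m$, within distance $T^{-2}$ of $\sigma$ and $h$ in $L^{16}$. Define
\begin{equation}\label{eq:u0}
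u_0(z):=\Ebb_z\Bigl[\Bigl(1-\frac\zeta T\Bigr)_+h_0(Z_\zeta)+\int_0^\zeta\Bigl(1-\frac sT\Bigr)_+\sigma_0(Z_s)\,ds\Bigr],\qquad d:=Ku_0-\sigma_0 .
\end{equation}
Average Duhamel's formula for $f$ over stopping horizons $s\in[0,T]$. This expresses $f$ as the right side of \cref{eq:u0} with $h,\sigma$ in place of $h_0,\sigma_0$, plus $T^{-1}\int_0^T\Ebb_z[f(Z_s);\zeta>s]\,ds$. The process without boundaries preserves $\mu\,dz$. It follows that $u_0-f=O(1/T)$ in $L^{16}(\mu\,dz)$ and in $L^1(\Gamma_+)$. Since $K$ is bounded from $L^{16}$ to $L^8$,
\begin{equation}\label{eq:residual}
\|d\|_{L^8(\mu\,dz)}+\bigl|\langle u_0,g\rangle_+-\langle\Scal h,g\rangle_+\bigr|\le C/T,\qquad |d|\le CmT\jap v .
\end{equation}

We now turn to the gas. At times $t_0\in J:=[2,S-2T-4]$, we launch marked particles from the walls with weight $h_0$ and from good pairs with weight $\sigma_0$. A launch takes place only if the window containing $t_0$ and the next window are regular. Denote the resulting source weights by $\tilde h$ and $\tilde\sigma$. A launched particle carries the factor
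\[
k(s)=\Bigl(1-\frac1T\int_{t_0}^s\one_{\rm good}\Bigr)_+\,\chi(s).
\]
Here $\chi=1$ until the window preceding the first irregular one. During that window, $\chi$ decreases to zero at a constant rate on the good times, which have measure at least $r/2$. Thus $k$ varies only at good pairs, and by time $t_0+2T+1$ the particle has left or $k=0$.

For a marked pair at time $t$, let $u(t,z,\eta)$ be the total of the source weights along its past trajectory, each multiplied by its factor $k(t)$. Define $\psi_{\rm age}$ and $\psi_{\rm irr}$ in the same way, with $k$ replaced by the parts of $-k'$ that come from its first and second factors. Then
\begin{equation}\label{eq:sup}
|u|\le CmT,\qquad|\psi_{\rm age}|\le Cm,\qquad|\psi_{\rm irr}|\le CmT/r .
\end{equation}
Finally, for $y=(x,v)$ put
\[
K^\eps u(t,y,\eta):=\int\bigl[u(t,z^*,\eta+y^*)-u(t,z,\eta+y)\bigr]\,\beta_v(dw,dn),
\]
where $z=(x-\eps n,w)$, $z^*=(x+\eps n,w')$, and $y^*=(x,v')$. The collision of $z^*$ with $y^*$ leaves the partner in the state $y$. Terms are zero if the configuration is not admissible or a colliding center lies outside $\Omega$.

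\begin{lemma}\label{lem:identity}
The weights $\tilde\sigma$, $\psi_{\rm age}$, $\psi_{\rm irr}$, and $K^\eps u$ are supported on good pairs and on times in $[1,S-1]$, and
\begin{equation}\label{eq:identity}
\av{\tilde hX}_-=\av{ug}_++\av{(K^\eps u-\tilde\sigma+\psi_{\rm age}+\psi_{\rm irr})X}.
\end{equation}
\end{lemma}
\begin{proof}
The support properties follow from the construction. Follow a marked particle in the gas that contains it. Between its contacts, $X$ is constant. Just before its exit, $X=g$. At a collision, the value of $q_s$ on the full configuration does not change, so
\[
X(s-)-X(s+)=q_s(\hat\eta+y')-q_s(\hat\eta+y)=X(s,y',\hat\eta)-X(s,y,\hat\eta).
\]
The marked particle is involved in no block while $k>0$. Hence
\[
X(t_0)=(kg)\big|_{\rm exit}-\int k'X\,ds+\sum_{\rm collisions}k(s)\bigl[X(s,y',\hat\eta)-X(s,y,\hat\eta)\bigr].
\]
Integrate over the launches. Invariance of $\Palm$ converts the first two terms on the right into $\av{ug}_+$ and $\av{(\psi_{\rm age}+\psi_{\rm irr})X}$. The flux formula and invariance of the flux under scattering convert the last term into $\av{K^\eps u\,X}$.
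\end{proof}

\subsection{Estimates for the weights}
It remains to check that the weights in \cref{eq:identity} are small in the sense required by \Cref{prop:erasure}. They involve only bounded time intervals, so \Cref{sec:added} applies.

\begin{lemma}\label{lem:weights}
Fix $T$ and $V_1$, and let $V\in\{V_0,V_1\}$. The following hold as $(\eps,S)\to(0,\infty)$, with $C$ independent of $T$ and $V$.
\begin{enumerate}
\item[(a)] $\|K^\eps u-\one_JKu_0\|_2\to0$, $\|\tilde\sigma-\one_J\sigma_0\|_2\to0$, and $\av{ug}_+\to\langle u_0,g\rangle_+$. Moreover, $\limsup\|\psi_{\rm age}\|_1\le Cm/T$.
\item[(b)] $I_V(\tilde\sigma)\to0$ and $I_V(\psi_{\rm age})\to0$. Also $I_V(\phi\one_J\one_{\rm good})\to0$ for every function $\phi(z)=O(\jap v)$.
\item[(c)] $r^{-1}\bigl(\|\psi_{\rm irr}\|_p+I_V(\psi_{\rm irr})\bigr)\to0$.
\item[(d)] For every set $\mathcal U$ of velocities, $\limsup I_V(\one_{\mathcal U}K^\eps u)\le CmT\int_{\mathcal U}\jap v^C\mu\,dv$.
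\end{enumerate}
\end{lemma}
\begin{proof}
Replacing ``good'' by ``isolated'' and omitting (R3) changes all these quantities negligibly. For $I_V$ this follows from \cref{eq:insertion}, since the relevant $y$ have total intensity $O(N)$. We make this replacement.

Call a marked pair at time $t$ \emph{exceptional} if some window meeting $[t-2T-2,t+2r]$ is irregular. By \Cref{lem:regular}, exceptional pairs have time-averaged measure at most $\eps^{1-o(1)}$, in the bulk and on the walls.

We need a similar bound under the collision flux measure. By \Cref{lem:explore}, outside a set of flux measure $O(\eps^c)$, the marked particle has at most $\ell$ collisions within time $4T+6$ of the given one. Each irregular window of a trajectory makes at most $\ell$ such collisions exceptional. So the exceptional collisions have time-averaged flux measure $O(\eps^c)$. The same counting shows that the time spent in $\Omega$ at non-isolated pairs during $[t-2T-2,t]$ tends to zero in flux measure.

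(a) Times within $2T+4$ of an endpoint of $J$ have relative measure $O(T/S)$ and can be ignored. At the other times of $J$, the preceding bounds allow us to replace $u$ by the expression inside the expectation in \cref{eq:u0}, evaluated on the actual backward trajectory. Expand the square of $K^\eps u-Ku_0$. Each quadratic term involves two choices of $(w,n)$ in the same environment $\eta$, and hence two copies with different marked seeds. By \Cref{lem:limit}(b), the expectation of each product converges to the product of the corresponding values of $u_0$. The linear terms converge in the same way. Dominated convergence gives the first limit.

The limit for $\tilde\sigma$ is immediate, and the boundary limit follows from \Cref{lem:limit}(b) with one seed. Finally, $\|\psi_{\rm age}\|_1$ is at most $Cm/T$ times the mean time that a launched particle spends in $\Omega$ up to age $2T+1$. In the limit this mean is bounded, by the exponential tail of the exit time.

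(b) Add a fresh particle $y$ to a marked pair. The past trajectories are unchanged. The quantities $u$, $\tilde\sigma$, and $\psi_{\rm age}$ can therefore change only in the following three situations.
\begin{itemize}
\item Neither pair is exceptional, but $y$ destroys isolation at the present time or at some past times. For each time, the responsible $y$ have intensity at most $CNr_0^3=\eps^{1-o(1)}$. The weights are Lipschitz in the time spent isolated, so this contribution tends to zero.
\item The original pair is exceptional. To have any effect, $y$ must pass within $3r_0$ of the past marked trajectory, or lie within $r_1$ of the marked particle at time $t$. These $y$ have intensity at most $\eps^{-o(1)}$.
\item Only the new pair is exceptional. Then $y$ lies within $r_1$ of the marked particle at time $t$ or at the start of the first irregular window. The new configuration contains at most $2\ell$ such particles. We integrate over $y$ by \cref{eq:insertion}, at the cost of a factor $2\ell$.
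\end{itemize}
The last two contributions are at most $\eps^{-o(1)}$ times the measure of the exceptional pairs. This proves (b). It also shows that the total effect of fresh particles on $u$ tends to zero under the collision flux measure.

(c) The weight $\psi_{\rm irr}$ vanishes unless the next window is irregular. Repeat the last two cases of (b) with this event in place of being exceptional. By \cref{eq:sup} and \Cref{lem:regular}, the quantity in (c) is at most $r^{-2}\eps^{7/(4p)-o(1)}$. It tends to zero because $7/(4p)>3/2$.

(d) Let $\tilde y$ be fresh for $(y,\eta)$. Explore backward for unit time, with first copy $\eta+y$ and second copy $\eta+y+z$ or $\eta+y^*+z^*$. If the backward ray of $\tilde y$ touches no explicit trajectory, then $\tilde y$ is also fresh for the second copy. Its contribution tends to zero by the proof of (b).

The backward ray spends a time at most $L/(V-1)$ in $\Omega$. Hence the $\tilde y$ that do touch an explicit trajectory have intensity at most
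\[
Cs_V\,\Ecal\Bigl(\frac{L(V+\sqrt\Ecal)}{V-1}+\eps\Bigr)\le Cs_V\Ecal^2 .
\]
Each of them changes $u$ by at most $CmT$. Integrating with \Cref{lem:explore}(a) proves (d).
\end{proof}

\subsection{Proof of the response theorem}
\begin{proof}[Proof of \Cref{thm:response}]
We first let $(\eps,S)\to(0,\infty)$, then $V_1\to\infty$, and finally $T\to\infty$. Upper limits refer to the first of these steps.

We begin by comparing \cref{eq:RX} with the left side of \cref{eq:identity}. By \cref{eq:duality,eq:contraction}, the deterministic difference $h-h_0\one_J$ contributes at most $CT^{-2}+o(1)$. For $\Psi_0=h_0\one_J-\tilde h$, \Cref{lem:regular} gives $\Ebb\int\Psi_0^2\,d\lambda=o(NS)$. Outside a negligible event, a later arrival changes $\Psi_0(a)$ only if it lies within $r_1$ of $a$ when $a$ arrives. Ordering the two arrivals in time bounds the double integral in \cref{eq:isometry} by $Cm^2NS\cdot Nr_1^3=o(NS)$. Therefore
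\[
\limsup\bigl|\Rcal_{\eps,S}(h,g)-\av{\tilde hX}_-\bigr|\le CT^{-2}.
\]

Next write
\[
K^\eps u-\tilde\sigma=d\,\one_J\one_{\rm good}+e .
\]
We estimate the four bulk terms in \cref{eq:identity} using \Cref{prop:erasure} and \Cref{lem:weights}.

For $\psi_{\rm irr}$, take $V=V_0$. By \cref{eq:sup} and part (c), $\av{\psi_{\rm irr}X}\to0$.

For $\psi_{\rm age}$, again take $V=V_0$. Part (a) and \cref{eq:sup} give $\limsup\|\psi_{\rm age}\|_p\le CmT^{-1/p}$. With part (b),
\[
\limsup|\av{\psi_{\rm age}X}|\le CmT^{-1/(2p)}\le CT^{-1/3}.
\]

For $d$, let $d_0$ be its restriction to $\{|d|\le\jap v\}$, and for $j\ge1$ let $d_j$ be its restriction to $\{2^{j-1}\jap v<|d|\le2^j\jap v\}$. By \cref{eq:residual} there are finitely many pieces, and they satisfy $|d_j|_{V_0}\le2^j$ and $\|d_j\|_2\le C2^{-3j}/T$. Applying \Cref{prop:erasure} to each piece gives
\[
\limsup|\av{d\,\one_J\one_{\rm good}X}|\le CT^{-1/2}.
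\]

For $e$, take $V=V_1$. We have $\|e\|_p\to0$ and $|e|\le CmT\jap v$. Split $e$ according to whether $|v|\le\sqrt{V_1}$. By parts (b) and (d), the first piece has $|\cdot|_{V_1}\le CmTV_1^{-1/2}$ and $\limsup I_{V_1}\le CmT$. The second piece has $|\cdot|_{V_1}\le CmT$ and $\limsup I_{V_1}\le CmTe^{-V_1/4}$. Hence
\[
\limsup|\av{eX}|\le CmT\,V_1^{-1/4}.
\]

Combining these bounds with part (a) and \cref{eq:residual}, we obtain
\[
\limsup_{(\eps,S)\to(0,\infty)}\bigl|\Rcal_{\eps,S}(h,g)-\langle\Scal h,g\rangle_+\bigr|\le CT^{-1/3}+CmT\,V_1^{-1/4}.
\]
The left side depends on neither $V_1$ nor $T$. Letting $V_1\to\infty$ and then $T\to\infty$ completes the proof.
\end{proof}

\section{Consequences for heat conduction}\label{sec:fourier}
\Cref{thm:response} reduces the conductance to a kinetic quantity. We evaluate it by comparison with an exact solution whose temperature profile is linear.

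\begin{proof}[Proof of \Cref{thm:fourier}]
The left reservoir has phase-space density $N(2\pi)^{-3/2}(1+\theta)^{-5/2}e^{-|v|^2/(2+2\theta)}$. Its logarithmic derivative at $\theta=0$ is $A$. Arrivals at the two walls are independent, so
\[
G_{\eps,S}(L)=\Rcal_{\eps,S}(A_l,A_r)\longrightarrow G(L):=\langle\Scal A_l,A_r\rangle_+ .
\]
The Poisson property of arrivals and departures gives
\[
\frac{\Var\mathcal Q_S}{2NS}=\|A_r\|_+^2-\Rcal_{\eps,S}(A_r,A_r)\longrightarrow\|A_r\|_+^2-\langle\Scal A_r,A_r\rangle_+ .
\]
Since $f=A$ solves \cref{eq:slab}, we have $\Scal(A_l+A_r)=A$. Thus this limit is also $G(L)$.

Let $f$ solve \cref{eq:slab} with $h=A_l$. The heat flux $j(f):=\int v_1Af\mu\,dv$ is independent of $x_1$, because $A\in\ker\Lcal$. Evaluating it at $x_1=L$ gives $j(f)=G(L)$. The function
\[
f_*:=\Bigl(1-\frac{x_1}L\Bigr)A-\frac BL
\]
solves the same equation in the interior, and $j(f_*)=\kappa/L$. The difference $\varphi=f-f_*$ has incoming data $B/L$ on both walls. Since $\|B\|_\pm^2=b$, the contraction property gives $\|\varphi\|_+\le\sqrt b/L$. By symmetry of $\Lcal$,
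\[
\frac d{dx_1}\int v_1B\varphi\,\mu\,dv=\int\varphi\,\Lcal B\,\mu\,dv=j(\varphi).
\]
Integration across the slab yields
\[
L\,j(\varphi)=\langle B,\varphi\rangle_+-\frac bL\in\Bigl[-\frac{2b}L,0\Bigr].
\]
As $G(L)=\kappa/L+j(\varphi)$, the stated bounds follow.
\end{proof}

\appendix
\section{The kinetic problem in a slab}\label{sec:appendix}
\begin{proof}[Proof of \Cref{lem:slab}]
Write $\Lcal=-\nu+\mathcal K$. Fix $0<\gamma<1/4$ and work in the norm $\sup e^{-\gamma|v|^2}|f|$. The weighted form of Grad's estimate \cite[Lemma~3]{Guo} states that the kernel of $\mathcal K$ satisfies
\[
\int|\mathcal K(v,w)|\,e^{\gamma(|w|^2-|v|^2)}\,e^{c|v-w|^2}\,dw\le C\jap v^{-1}.
\]
Its only local singularity is of order $|v-w|^{-1}$. Hence $\mathcal K$ is a norm limit of operators with smooth, compactly supported kernels.

Let $\mathcal G$ be the inverse of $v_1\partial_{x_1}+\nu$ with zero incoming data; it is bounded in our norm. For a smooth, compactly supported kernel, removing the velocities with $|w_1|<\rho$ changes $\mathcal K\mathcal G$ by $O(\rho)$. The remaining operator maps the unit ball to uniformly Lipschitz functions with a fixed compact support. Thus $\mathcal K\mathcal G$ is compact.

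Every solution of \cref{eq:slab} with finite norm satisfies
\[
\|f\|_+^2-2\int_0^L\!\!\int f\,\Lcal f\,\mu\,dv\,dx_1=\|h\|_-^2 .
\]
If $h=0$, this forces $\Lcal f=0$, then $\partial_{x_1}f=0$, and so $f=0$. The Fredholm alternative gives a unique solution for each $\gamma$, and these solutions coincide. The same identity shows that $\Scal$ is a contraction.

On functions of $v$ alone, $1-\nu^{-1}\mathcal K$ is Fredholm of index zero, and its kernel consists of the collision invariants. Hence $\Lcal B=\phi$ is solvable for every tempered $\phi$ orthogonal to them. This applies to $\phi=v_1A$. The solution orthogonal to the invariants is unique, so it is independent of $\gamma$ and odd in $v_1$.
\end{proof}

\end{document}
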